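\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{mydef}[mytheo]{Definition}
\newtheorem{myrem}[mytheo]{Remark}
\newtheorem{mylem}[mytheo]{Lemma}
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mypropo}[mytheo]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\PP}{\textsf{P}}
\newcommand{\EE}{\textsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Per}{\mathrm{Per}}

\begin{document}

\title[THE RANK OF INHOMOGENEOUS RANDOM MATRICES]{THE SHARP EXPONENTIAL RATE FOR THE RANK OF INHOMOGENEOUS RANDOM MATRICES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $n\times n$ random matrix with independent real entries, none of which takes any single value with probability greater than $b<1$. We prove that the rank of $A$ is at most $n-k$ with probability at most $(b+o(1))^{kn}$, uniformly in $1\le k\le n$. The base $b$ is optimal. The entries may have different distributions, and no moments are assumed. This sharpens the bounds $e^{-ckn}$ of Rudelson, of Dai, Song and Wang, of Hunter, Kwan, Sauermann and Sawhney, and of Polavarapu. For Rademacher and Bernoulli matrices it proves the conjectured rate $(1/2+o(1))^{kn}$ for every corank; for growing $k$ this rate was known only in the Bernoulli case with $k=o(\sqrt{\log n})$. The proof counts the possible row spaces, using almost periods when $k$ is small compared with $n$ and the reverse Minkowski theorem when $k$ is proportional to $n$.
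\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ random matrix with independent entries. The first question about its rank is how likely $A$ is to be singular. For Rademacher entries, Kahn, Koml\'os and Szemer\'edi \cite{KKS} found an exponential bound. Tao and Vu \cite{TV1,TV2} and Bourgain, Vu and Wood \cite{BVW} lowered its base, and Tikhomirov \cite{Tik} reached the optimal one:
\[
\PP(\det A=0)=\Big(\frac12+o(1)\Big)^n .
\]
More precise results for i.i.d. finitely supported entries can be found in \cite{JSS1,HSW}.

The corresponding large deviation problem asks for the probability that the rank is at most $n-k$. For i.i.d. non-constant subgaussian entries and $k\le c\sqrt n$, Rudelson \cite{Rud} proved
\begin{equation}\label{Eq_ckn}
\PP(\rank A\le n-k)\le e^{-ckn}.
\end{equation}
Dai, Song and Wang \cite[Theorem 1.1]{DSW} obtained \eqref{Eq_ckn}, in the same range of $k$, for independent entries with possibly different distributions such that
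\begin{equation}\label{Eq_subg}
\EE a_{ij}=0,\qquad \EE a_{ij}^2=1,\qquad \Vert a_{ij}\Vert_{\psi_2}\le K .
\end{equation}
Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} then proved \eqref{Eq_ckn} for all $1\le k\le n$ in the Rademacher case. Polavarapu \cite{Pol} extended their theorem, with $c=c(b)$, to independent entries satisfying only
\begin{equation}\label{Eq_atom}
\sup_{x\in\R}\PP(a_{ij}=x)\le b<1 .
\end{equation}
For symmetric matrices, see Liang, Yu and Yu \cite{LYY}.

These results leave the constant $c$ undetermined. In a Rademacher matrix, $k+1$ given rows coincide with probability $2^{-kn}$, which leads to the conjecture that
\begin{equation}\label{Eq_conj}
\PP(\rank A\le n-k)=\Big(\frac12+o(1)\Big)^{kn};
\end{equation}
see Vu \cite{Vu}, and \cite[Section 1.1]{HKSS} for the statement with arbitrary $k$. Jain, Sah and Sawhney \cite{JSS2} established the sharp rate for fixed $k$. Song and Wang \cite{SW} proved the rate $(1-p+o(1))^{kn}$ for i.i.d. Bernoulli$(p)$ entries with $p\le 1/2$ and $k=o(\sqrt{\log n})$. To our knowledge, this is the widest range in which the sharp rate has been obtained.

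Our main result gives the optimal constant for every $k$, under the assumption \eqref{Eq_atom} alone.

\begin{mytheo}\label{Theo_main}
For every $\varepsilon>0$ there is $n_{\ref{Theo_main}}$, depending only on $\varepsilon$, with the following property. Let $n\ge n_{\ref{Theo_main}}$, let $b\in(0,1)$, and let $A$ be an $n\times n$ matrix with independent real entries satisfying \eqref{Eq_atom}. Then for all $1\le k\le n$,
\[
\PP(\rank A\le n-k)\le (b+\varepsilon)^{kn}.
\]
\end{mytheo}

We study the row space $V$ of $A$ through the largest probability $\rho(V)$ with which a row falls in a translate of $V$. For $k\le\kappa n$, with $\kappa$ small, we ask whether $\rho(V)$ grows much when a small block of coordinates is frozen. If it does, we apply the swapping argument of \cite{KKS,TV1}, in the form used in \cite{HKSS}. If it does not, we count the possible subspaces $V$. This division is modelled on Tao and Vu \cite{TV2}, who counted their exceptional hyperplanes by a Freiman-type theorem. We use instead a relative small ball inequality and an elementary bound on the number of almost periods of a distribution. This part of the proof covers $k=1$ and does not use Tikhomirov's theorem, although Section \ref{Sec_expose} is inspired by his $\ell^2$-decrement argument.

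For $k>\kappa n$ we can afford errors of size $e^{o(n^2)}$. We use the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} to show that $\rho(V)$ is accounted for by a rational subspace of small height. We then prove that such subspaces have a net of size $e^{o(n^2)}$, where the distance between two subspaces is the codimension of their intersection in either one.

For identically distributed entries, simple lower bounds match Theorem \ref{Theo_main}.

\begin{mycoro}\label{Coro_iid}
Let the entries of $A$ be independent copies of a fixed real random variable $\xi$ with $b=\sup_x\PP(\xi=x)\in(0,1)$. Then
\[
\PP(\rank A\le n-k)=(b+o(1))^{kn}\qquad\text{as }n\to\infty,
\]
uniformly in $k$, in each of the following cases:
\begin{enumerate}
\item $\PP(\xi=0)=b$ and $1\le k\le n$;
\item $\xi$ is uniform on a finite set and $1\le k\le n-1$;
\item $\xi$ is arbitrary and $k_n\le k\le n-1$, where $k_n\to\infty$.
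\end{enumerate}
In particular, \eqref{Eq_conj} holds for all $1\le k\le n-1$.
\end{mycoro}

\begin{myrem}
Case (1) shows that the base $b$ in Theorem \ref{Theo_main} cannot be lowered for any $b$ or $k$. The value $k=n$ has to be left out of \eqref{Eq_conj}, since a sign matrix is never zero.
\end{myrem}

\begin{myrem}
If $\xi$ satisfies \eqref{Eq_subg}, then $K\ge1$ and $\EE\xi^4\le 2K^4$. By the Cauchy--Schwarz inequality, $(1+x^2)^2\le 8(2K^4+x^4)\,\PP(\xi\ne x)$ for all $x$. Hence \eqref{Eq_atom} holds with $b=1-1/(16K^4)$, and Theorem \ref{Theo_main} contains \cite[Theorem 1.1]{DSW}. Our method concerns exact linear dependence, and we make no claim about the singular value estimate \cite[Theorem 1.2]{DSW}.
\end{myrem}

The paper is arranged as follows. Section 2 contains the notation and the tools. Section 3 treats incompressible row spaces of codimension at most $\kappa n$, and Section 4 treats large codimension. Theorem \ref{Theo_main} and Corollary \ref{Coro_iid} are proved in Section 5.

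\section{Preliminaries}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $e_1,\dots,e_n$ is the standard basis of $\R^n$. For $I\subset[n]$, let $\R^I=\spn(e_j:j\in I)$ and let $x_I$ be the orthogonal projection of $x$ onto $\R^I$. The rows of $A$ are $\Row_i(A)$, and their span is $\mathcal R(A)$. For a subspace $V\subset\R^n$ put
\[
d_I(V)=|I|-\dim(V\cap\R^I).
\]
This is the rank of the vectors $e_j+V$, $j\in I$, in $\R^n/V$. For a random vector $X$ in $\R^n$ put
\[
\rho^X_I(V)=\sup_{y\in\R^n}\PP(X_I\in V+y),\qquad \rho^X(V)=\rho^X_{[n]}(V),
\]
and let
\[
\rho(V)=\max_{i\in[n]}\rho^{\Row_i(A)}(V).
\]
If the coordinates of $X$ are independent, then $\rho_I^X(V)$ does not decrease when $V$ is enlarged or $I$ is made smaller. A prime on a random vector denotes an independent copy. Constants are indexed by the statement in which they first appear.

\subsection{Reduction to finitely many values}

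\begin{mydef}
Let $q\ge2$ be an integer and $\beta\in(0,1)$. A random variable is $(q,\beta)$-admissible if all its atoms have mass at most $\beta$ and it has the form $x_\iota$, where $\iota$ is uniform on $[q]$ and $x_1,\dots,x_q$ are real numbers, not necessarily distinct. A random vector or matrix is $(q,\beta)$-admissible if its entries are independent and $(q,\beta)$-admissible.
\end{mydef}

\begin{mylem}\label{Lem_mix}
Suppose that $\beta=(\lfloor bq\rfloor+1)/q<1$. The law of a matrix with independent entries satisfying \eqref{Eq_atom} is a mixture of laws of $(q,\beta)$-admissible matrices.
\end{mylem}

\begin{proof}
Realize $a_{ij}$ as $F_{ij}^{-1}((\iota_{ij}-u_{ij})/q)$, where $F_{ij}^{-1}$ is its quantile function, $\iota_{ij}$ is uniform on $[q]$, $u_{ij}$ is uniform on $(0,1)$, and all these variables are independent. Condition on the $u_{ij}$. A level set of $F_{ij}^{-1}$ is an interval of length at most $b$, so it contains at most $\lfloor bq\rfloor+1$ terms of a progression with step $1/q$.
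\end{proof}

\emph{From here to the end of Section 4, $q$ and $\beta$ are fixed, ``admissible'' means $(q,\beta)$-admissible, and $A$ is an admissible $n\times n$ matrix.} All constants may depend on $q$ and $\beta$, but not on the values of the entries.

An admissible vector takes at most $q^n$ values, and the supremum defining $\rho_I^X(V)$ is attained at a point of $\supp X_I$. The first part of the next lemma is Odlyzko's bound \cite{Odl}.

\begin{mylem}\label{Lem_odl}
\begin{enumerate}
\item If $X$ is admissible, then $\rho_I^X(V)\le\beta^{d_I(V)}$.
\item Let $Z_1,\dots,Z_m$ be independent admissible vectors in $\R^n$, let $W$ be a fixed subspace, and put $U_t=W+\spn(Z_1,\dots,Z_t)$. For integers $s,u\ge0$,
\[
\PP\big(\dim U_m\le n-s\ \text{ and }\ \dim U_m\le\dim W+m-u\big)\le 2^m\beta^{su}.
\]
\end{enumerate}
\end{mylem}

\begin{proof}
Choose $B\subset I$ of size $d_I(V)$ such that the $e_j+V$, $j\in B$, are linearly independent. Given the other coordinates, at most one value of $X_B$ puts $X_I$ in $V+y$. This gives (1). On the event in (2), there are $u$ indices $t$ for which $Z_t\in U_{t-1}$ and $\dim U_{t-1}\le n-s$. Fix these indices, expose the vectors in order, and apply (1).
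\end{proof}

\subsection{Decomposition of the set of subspaces}
The first notion below is an exact analogue of the compressible vectors of Rudelson and Vershynin \cite{RV}. The second is taken from \cite{HKSS}, with a different threshold.

\begin{mydef}
Let $\delta\in(0,1/10)$, and let $V\subset\R^n$ have codimension $k\ge1$.
\begin{itemize}
\item $V$ is compressible if $d_{[n]\setminus S}(V)<\delta k$ for some $S\subset[n]$ with $|S|\le\delta n$. Otherwise $V$ is incompressible.
\item $V$ is thin if $\rho(V)\le\beta^{(1-5\delta)n}$. Otherwise $V$ is thick.
\end{itemize}
\end{mydef}

\begin{mylem}\label{Lem_comp}
For $1\le k\le n$,
\begin{align*}
\PP(\rank A=n-k,\ \mathcal R(A)\text{ is compressible})&\le (2e/\delta)^{\delta n}\beta^{(1-2\delta)kn},\\
\PP(\rank A=n-k,\ \mathcal R(A)\text{ is thin})&\le n^k\beta^{(1-5\delta)kn}.
\end{align*}
\end{mylem}

\begin{proof}
If $V=\mathcal R(A)$ has codimension $k$, then $\ker A=V^\perp$ and
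\[
\dim(\ker A\cap\R^S)=k-d_{[n]\setminus S}(V).
\]
So in the compressible case there is a set $S$ with $|S|\le\delta n$ such that the columns indexed by $S$ have rank at most $|S|-\lceil(1-\delta)k\rceil$. By Lemma \ref{Lem_odl}(2) with $W=\{0\}$ and $s=n-|S|$, this has probability at most $2^{\delta n}\beta^{(1-\delta)^2kn}$ for a given $S$. There are at most $(e/\delta)^{\delta n}$ sets $S$.

For the second bound, choose $n-k$ rows that span $\mathcal R(A)$, in at most $n^k$ ways, and condition on them. If their span is thin, each other row lies in it with probability at most $\beta^{(1-5\delta)n}$.
\end{proof}

\subsection{A relative small ball inequality}
The next result plays the part of \cite[Proposition 2.1]{HKSS}. There $X$ is compared with a vector most of whose coordinates vanish. We need a comparison in which only $\delta n$ coordinates are changed.

\begin{mypropo}\label{Pro_rel}
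Let $\delta\in(0,1)$ and $n\ge4/\delta$. For every admissible $X$, every $I\subset[n]$ and every subspace $W\subset\R^n$,
\[
\rho_I^X(W)\le C_{\ref{Pro_rel}}\,e^{-c_{\ref{Pro_rel}}d_I(W)}\max\big\{\rho^X_{I'}(W): I'\subset I,\ |I\setminus I'|\le\delta n\big\},
\]
where $C_{\ref{Pro_rel}},c_{\ref{Pro_rel}}>0$ depend only on $q$ and $\delta$.
\end{mypropo}

\begin{proof}
We may assume $d=d_I(W)\ge1$. Fix $y\in\R^I$. Write $X_I=\EE X_I+\Theta\xi$, where $\Theta$ is an invertible diagonal operator on $\R^I$ and the coordinates of $\xi$ are independent with mean zero and variance one. Every atom has mass at least $1/q$, so $|\xi_j|\le\sqrt q$. Let $\Pi$ be the orthogonal projection of $\R^I$ with kernel $\Theta^{-1}(W\cap\R^I)$. It has rank $d$, and the event $X_I\in W+y$ has the form $\Pi\xi=z$ for a fixed $z$ in its range.

Split $I$ into $\ell=\lceil4/\delta\rceil$ blocks $I_1,\dots,I_\ell$, possibly empty, of size at most $\delta n/2$. Put
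\[
Q_{st}=\langle\xi_{I_s},\Pi\xi_{I_t}\rangle-\EE\langle\xi_{I_s},\Pi\xi_{I_t}\rangle,\qquad L_t=-2\langle\xi_{I_t},z\rangle .
\]
Then
\[
\Vert\Pi\xi-z\Vert_2^2=d+\Vert z\Vert_2^2+\sum_{s,t}Q_{st}+\sum_tL_t .
\]
If $\Pi\xi=z$, one of the variables $Q_{st}$, $L_t$ therefore has absolute value at least $h=(d+\Vert z\Vert_2^2)/(2\ell^2)$.

The Hanson--Wright inequality \cite[Theorem 1.1]{RVHW} states that for every matrix $H$,
\[
\PP\big(|\langle\xi,H\xi\rangle-\EE\langle\xi,H\xi\rangle|\ge h\big)\le 2\exp\Big(-c(q)\min\Big\{\frac{h^2}{\Vert H\Vert_{\mathrm{HS}}^2},\frac{h}{\Vert H\Vert}\Big\}\Big).
\]
The matrix of $Q_{st}$ is a block of $\Pi$, so $\Vert H\Vert\le1$ and $\Vert H\Vert_{\mathrm{HS}}^2\le d$. Hence $\PP(|Q_{st}|\ge h)\le2e^{-cd}$ with $c=c(q,\delta)>0$. Hoeffding's inequality gives the same bound for $L_t$, because $h^2\ge d\Vert z\Vert_2^2/\ell^4$.

Each of these at most $2\ell^2$ events is determined by the coordinates in at most two blocks. Conditionally on those coordinates, $X_I\in W+y$ has probability at most $\rho^X_{I'}(W)$, where $I'$ is the union of the other blocks. A union bound finishes the proof.
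\end{proof}

\subsection{The number of almost periods}
Let $Y$ be a random vector taking finitely many values in a finite-dimensional real vector space. Define
\[
\omega=\PP(Y=Y'),\qquad \psi(g)=\frac{\PP(Y-Y'=g)}{\omega},\qquad \Per(\eta)=\{g:\psi(g)\ge1-\eta\}.
\]
Let $\Gamma$ be any finitely generated subgroup containing the values of $Y$, and let $d\chi$ be the Haar probability measure on its group of characters. By orthogonality, $d\sigma=\omega^{-1}|\EE\chi(Y)|^2\,d\chi$ is a probability measure and
\begin{equation}\label{Eq_fourier}
\psi(g)=\int\chi(g)\,d\sigma(\chi),\qquad g\in\Gamma .
\end{equation}
In particular $0\le\psi\le1$.

\begin{mylem}\label{Lem_per}
Let $0<\eta\le1/4$ and $r=\dim\spn\Per(\eta)$. Then
\[
|\Per(\eta)|\le\frac2\omega\qquad\text{and}\qquad |\Per(\eta)|\le\frac{16\,(C_{\ref{Lem_per}}\sqrt\eta)^r}{\omega},
\]
where $C_{\ref{Lem_per}}\ge2$ is an absolute constant.
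\end{mylem}

\begin{proof}
The first bound follows from $\sum_g\psi(g)=1/\omega$. For the second, let $\mathcal P=\Per(\eta)$, a finite symmetric set. We may assume $r\ge1$. Choose $p_1,\dots,p_r\in\mathcal P$ spanning a parallelepiped of maximal volume. By Cramer's rule, every element of $\mathcal P$ has coordinates in $[-1,1]$ with respect to this basis.

Let $Z_0$ be uniform on $\mathcal P$, and let $T=\lceil1/\eta\rceil\le2/\eta$. Let each of $\zeta_1,\dots,\zeta_r$ be a sum of $T$ independent steps equal to $-1,0,1$ with probabilities $\frac18,\frac34,\frac18$. Taking all variables independent, put
\[
Z=Z_0+Z_0'+\sum_{i=1}^r\zeta_ip_i .
\]
Given $Z_0'$ and $Z_0\in\mathcal P$, the equation $Z=z$ can hold only if each $\zeta_i$ lies in an interval of length $2$ that does not depend on $Z_0$. The atoms of $\zeta_i$ have mass $O(T^{-1/2})$. Summing over the values of $Z_0$ gives $\PP(Z=z)\le(C\sqrt\eta)^r/|\mathcal P|$ for every $z$. Thus
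\begin{equation}\label{Eq_upper}
\EE\psi(Z)\le\frac{(C\sqrt\eta)^r}{|\mathcal P|\,\omega}.
\end{equation}

For a lower bound, let $w(\chi)=\EE\chi(Z_0)$, which is real, and let $S(\chi)=\sum_i(1-\operatorname{Re}\chi(p_i))$. By \eqref{Eq_fourier}, $\int(1-w)\,d\sigma\le1/4$ and $\int S\,d\sigma\le r\eta$. By Markov's inequality, the set where $w\ge1/2$ and $S\le4r\eta$ has $\sigma$-measure at least $1/4$. Since $1-x\ge e^{-2x}$ on $[0,1/2]$,
\[
\EE\chi(Z)=w(\chi)^2\prod_{i=1}^r\Big(1-\frac{1-\operatorname{Re}\chi(p_i)}4\Big)^T\ge w(\chi)^2e^{-TS(\chi)/2}\ge0
\]
for every $\chi$. Hence $\EE\psi(Z)\ge e^{-4r}/16$ by \eqref{Eq_fourier}. Compare this with \eqref{Eq_upper}.
\end{proof}

\subsection{Counting subspaces by sampling}

\begin{mylem}\label{Lem_count}
Let $U\subset\R^n$ be a subspace, let $\nu$ be a finitely supported measure on $\R^n$ of total mass $|\nu|>0$, and let $\Sigma\subset\R^n$ be a finite set containing $0$. Let $m,s\ge0$ be integers and $\lambda>0$. Suppose that every subspace $V$ in a family $\mathcal V$ has these properties:
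\begin{enumerate}
\item $V=U+\spn(V\cap\Sigma)$ and $\dim V\le\dim U+m+s$;
\item $\nu(V\setminus W)\ge\lambda$ for every subspace $W$ with $U\subset W\subset V$ and $\dim W<\dim U+m$.
\end{enumerate}
Then $|\mathcal V|\le(|\nu|/\lambda)^m|\Sigma|^s$.
\end{mylem}

\begin{proof}
Sample independently $m$ vectors from $\nu/|\nu|$ and $s$ uniform vectors from $\Sigma$. Fix $V\in\mathcal V$. By (2), with probability at least $(\lambda/|\nu|)^m$ the first $m$ vectors lie in $V$ and are linearly independent modulo $U$. By (1), some choice of the last $s$ vectors then makes the span of $U$ and all the sampled vectors equal to $V$. These events are disjoint for different $V$.
\end{proof}

\subsection{Lattices}
A lattice is a discrete subgroup of $\R^N$ of any rank. Its determinant is its covolume in its span, and $\det\{0\}=1$. A subspace $E\subset\R^N$ is rational if it is spanned by integer vectors, and its height is $H(E)=\det(E\cap\Z^N)$. The number $H(E)^2$ is a positive integer, and $H(E^\perp)=H(E)$; see \cite{Sch}.

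\begin{mylem}\label{Lem_box}
If $E$ is rational and $R\ge1$ is an integer, then
\[
|E\cap\{-R,\dots,R\}^N|\ge R^{\dim E}/H(E).
\]
\end{mylem}

\begin{proof}
By Vaaler's theorem \cite{Vaa}, every section of $[-1/2,1/2]^N$ by a linear subspace has volume at least $1$. So $E\cap[-R/2,R/2]^N$ has volume at least $R^{\dim E}$. By averaging, some translate of it inside $E$ contains at least $R^{\dim E}/H(E)$ integer points. Subtract one of these points from all of them.
\end{proof}

\begin{mylem}[Regev and Stephens-Davidowitz {\cite[Theorem 1.2]{RS}}]\label{Lem_RM}
Let $\Gamma\subset\R^N$ be a lattice all of whose sublattices have determinant at least $1$, and let $t=10(\log N+2)$. Then
\[
\sum_{v\in\Gamma}\exp(-\pi t^2\Vert v\Vert_2^2)\le\frac32 .
\]
\end{mylem}

For a lattice that is not of full rank, this follows by working in its span, since increasing $t$ decreases the sum.

\section{Incompressible subspaces}

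This section deals with the row spaces not covered by Lemma \ref{Lem_comp}, when $k/n$ is small.

\begin{mypropo}\label{Pro_small}
For every $\delta\in(0,1/10)$ there are $\kappa>0$ and $n_{\ref{Pro_small}}$, depending only on $q,\beta,\delta$, such that for $n\ge n_{\ref{Pro_small}}$ and $1\le k\le\kappa n$,
\[
\PP(\rank A=n-k,\ \mathcal R(A)\text{ is thick and incompressible})\le\beta^{kn}.
\]
\end{mypropo}

The proof uses a large constant $M$, a large constant $L$, a small constant $\eta$ and a small constant $\kappa\le\delta$. They are chosen in this order and depend only on $q,\beta,\delta$. Throughout, $k\le\kappa n$ and $n$ is large in terms of all of them.

We call a subspace $V$ of codimension $k$ \emph{flat} if
\begin{equation}\label{Eq_flat}
\rho_I^{\Row_i(A)}(V)\le e^{Mk}\rho(V)\qquad\text{for all }i\in[n]\text{ and all }I\text{ with }|I|\ge(1-4\delta)n .
\end{equation}
We first dispose of the subspaces that are not flat, and then count the flat ones.

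\subsection{Subspaces that are not flat}
The following is the swapping argument of \cite{KKS,TV1,HKSS}, with a truncated row in place of a lazy random vector.

\begin{mylem}\label{Lem_swap}
If $M=M(q,\beta,\delta)\ge1$ is large enough, then
\[
\PP(\rank A=n-k,\ \mathcal R(A)\text{ is thick and not flat})\le\tfrac12\beta^{kn}.
\]
\end{mylem}

\begin{proof}
Let $V$ have codimension $k$ and be thick and not flat. There are a row $X$, a set $I$ with $|I|\ge(1-4\delta)n$ and a point $y\in\supp X_I$ such that $Y=X_I-y$ satisfies $\PP(Y\in V)>e^{Mk}\rho(V)$. There are at most $n(2q)^n$ such triples. Fix one, and let $\mathcal V$ be the finite family of possible values $V$ of $\mathcal R(A)$ that correspond to it.

Let $m=\lfloor\delta n\rfloor$, and let $Y_1,\dots,Y_m$ be independent copies of $Y$, independent of $A$. If $V\in\mathcal V$ and $\dim W<m$, then Lemma \ref{Lem_odl} gives $\PP(Y\in W)\le\beta^{(1-5\delta)n}<\rho(V)$. So with probability at least $(e^{Mk}\rho(V)/2)^m$, the vectors $Y_1,\dots,Y_m$ are linearly independent and lie in $V$.

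Suppose this happens and $\mathcal R(A)=V$. Then for some $S\subset[n]$ of size $n-k-m$, the space
\[
U_S=\spn(Y_1,\dots,Y_m)+\spn(\Row_i(A):i\in S)
\]
equals $V$, and the other $m+k$ rows lie in $V$. Therefore
\[
\PP(\mathcal R(A)=V)\,\big(e^{Mk}\rho(V)/2\big)^m\le\sum_S\PP(U_S=V)\,\rho(V)^{m+k}.
\]
Cancel $\rho(V)^m$ and sum over $V\in\mathcal V$ to get $\PP(\mathcal R(A)\in\mathcal V)\le4^ne^{-Mkm}$. The probability in the lemma is thus at most $n(8q)^ne^{-M\delta kn/2}$, which suffices for large $M$.
\end{proof}

From now on $M$ is fixed.

\subsection{Size of a class of flat subspaces}
Consider the possible values $V$ of $\mathcal R(A)$ that have codimension $k$ and are flat and incompressible. Put $r=\lceil\delta k\rceil\le\delta n$. By incompressibility, we can choose one after another $\lfloor\delta n/r\rfloor$ disjoint sets $B_t\subset[n]$ with
\begin{equation}\label{Eq_blocks}
|B_t|=d_{B_t}(V)=r .
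\end{equation}
Their union $J$ satisfies $\delta n/2\le|J|\le\delta n$.

Divide these subspaces into classes according to the set $J$, the number $\rho=\rho(V)$, and a row $X$ of $A$ for which $\rho^X(V)=\rho$. Since $\rho$ is a positive multiple of $q^{-n}$, there are at most $n(2q)^n$ classes. We fix one class $\mathcal V$. After a permutation of the coordinates, we may assume that $J=\{m_0+1,\dots,m_1\}$, where
\[
m_2=n-\lfloor\delta n\rfloor,\qquad m_1=m_2-\lfloor\delta n\rfloor,\qquad m_0=m_1-|J|\ge(1-3\delta)n .
\]

Let $\Omega_j=\supp X_{[j]}$ and $\Delta_j=\Omega_j-\Omega_j$, so that $0\in\Delta_{j-1}\subset\Delta_j$. For $V\in\mathcal V$ define
\[
V_j=\spn\big(V\cap(\Delta_j-\Delta_j)\big).
\]
Then $V_{j-1}\subset V_j\subset V\cap\R^{[j]}$. For $x,x'$ both in $\Omega_j$, or both in $\Delta_j$, we have
\begin{equation}\label{Eq_cong}
x-x'\in V\iff x-x'\in V_j .
\end{equation}
Let $\Sigma$ be the union of $\Delta_n-\Delta_n$ and the supports of all the rows of $A$. Then $|\Sigma|\le q^{4n}+nq^n\le q^{5n}$, and each of the spaces $V$, $V_j$ is spanned by elements of $\Sigma$.

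By Proposition \ref{Pro_rel} and \eqref{Eq_flat}, there is an integer $s\le C(q,\beta,\delta)k$ such that for all $V\in\mathcal V$,
\begin{equation}\label{Eq_escape}
W\subset V,\quad m_0\le j\le n,\quad d_{[j]}(W)\ge s\quad\Longrightarrow\quad\rho^X_{[j]}(W)\le\rho/4 .
\end{equation}
We take $\kappa$ so small that $s\le\lfloor\delta n\rfloor$.

\begin{mylem}\label{Lem_first}
Let $m_0\le j\le n$. Then $\dim V_j>j-s$ for all $V\in\mathcal V$, and
\[
|\{V_j:V\in\mathcal V\}|\le e^{C_{\ref{Lem_first}}kn}\rho^{-j},
\]
where $C_{\ref{Lem_first}}$ depends only on $q,\beta,\delta$.
\end{mylem}

\begin{proof}
For each $V\in\mathcal V$ there is $y\in\Omega_j$ with $\PP(X_{[j]}-y\in V)=\rho^X_{[j]}(V)\ge\rho$. By \eqref{Eq_cong}, also $\PP(X_{[j]}-y\in V_j)\ge\rho$. Now \eqref{Eq_escape} gives $j-\dim V_j<s$.

Fix $y$, and let $\nu$ be the law of $X_{[j]}-y$. If $W\subset V_j$ and $\dim W<j-s$, then $\nu(V_j\setminus W)\ge\rho/2$ by \eqref{Eq_escape}. Apply Lemma \ref{Lem_count} with $U=\{0\}$ and $m=j-s$, and sum over $y$. The number of spaces $V_j$ is at most $q^n(2/\rho)^{j-s}q^{5ns}$.
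\end{proof}

Call a coset of $V$ \emph{heavy} if it contains $X_{[m_2]}$ with probability at least $\rho/4$, and let $D=D(V)$ be the number of heavy cosets. Then $1\le D\le4/\rho$. By \eqref{Eq_cong}, the space $V_{m_2}$ determines $D$, as well as the intersections of the heavy cosets with $\Omega_{m_2}$.

\begin{mylem}\label{Lem_last}
The number of $V\in\mathcal V$ with a given value of $V_{m_2}$ is at most $e^{C_{\ref{Lem_last}}kn}D^{\,n-m_2}$, where $C_{\ref{Lem_last}}$ depends only on $q,\beta,\delta$.
\end{mylem}

\begin{proof}
Let $U$ be the given value, and choose representatives $z_1,\dots,z_D\in\Omega_{m_2}$ of the heavy cosets, depending only on $U$. Put $\widetilde X=X-X_{[m_2]}$. For $y\in\Omega_n$, let $\nu$ be the sum of the laws of $z_t+\widetilde X-y$ over $t\le D$, so that $|\nu|=D$.

Consider those $V$ for which $V_{m_2}=U$ and $\PP(X-y\in V)=\rho$. Let $m=n-m_2-s$, and suppose that $U\subset W\subset V$ and $\dim W<\dim U+m$. Then $\dim W<n-s$, so \eqref{Eq_escape} gives
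\[
\PP(X-y\in V\setminus W)\ge3\rho/4 .
\]
Given $\widetilde X$, this event confines $X_{[m_2]}$ to one coset of $V$. The cosets that are not heavy therefore contribute at most $\rho/4$. Each heavy coset has probability at most $e^{Mk}\rho$ by \eqref{Eq_flat}. Also, $X_{[m_2]}\in z_t+V$ implies $X_{[m_2]}-z_t\in U\subset W$. It follows that
\[
\rho/2\le e^{Mk}\rho\sum_{t=1}^D\PP(z_t+\widetilde X-y\in V\setminus W)=e^{Mk}\rho\,\nu(V\setminus W).
\]
By Lemma \ref{Lem_first}, $\dim V\le n\le\dim U+m+2s$. Apply Lemma \ref{Lem_count} with $2s$ in place of $s$, and sum over $y$. The number of spaces is at most $q^n(2e^{Mk}D)^mq^{10ns}$.
\end{proof}

These two lemmas give the bound $e^{O(kn)}\rho^{-n}$ for $|\mathcal V|$. We need to improve it by a factor $e^{-Ckn}$ with $C$ large. If $D$ is much smaller than $1/\rho$, Lemma \ref{Lem_last} already provides this factor. Otherwise it comes from the coordinates between $m_1$ and $m_2$.

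\subsection{Exposing the coordinates}\label{Sec_expose}

\begin{mylem}\label{Lem_expose}
Let $L\ge1$ and $0<\eta\le C_{\ref{Lem_per}}^{-2}$. If $\kappa$ is small enough in terms of $q,\beta,\delta,L,\eta$, then
\[
\big|\{V_{m_2}:V\in\mathcal V,\ D(V)>e^{-Lk}/\rho\}\big|\le e^{C_{\ref{Lem_expose}}kn}\,(C_{\ref{Lem_per}}\sqrt\eta)^{\delta^2kn/4}\,\rho^{-m_2},
\]
where $C_{\ref{Lem_expose}}$ depends on $q,\beta,\delta,L$, but not on $\eta$.
\end{mylem}

\begin{proof}
Let $V\in\mathcal V$ satisfy $D(V)>e^{-Lk}/\rho$. Let $\omega_j,\psi_j,\Per_j,\sigma_j$ be the objects of Section 2.5 for the random vector $X_{[j]}+V$ in $\R^n/V$. For all $j$ we use the group $\Gamma$ generated by the values of $X_ie_i+V$, $i\in[n]$. If $\phi_i(\chi)=|\EE\chi(X_ie_i+V)|^2\in[0,1]$, then
\[
\omega_j=\int\prod_{i\le j}\phi_i\,d\chi,\qquad d\sigma_j=\omega_j^{-1}\prod_{i\le j}\phi_i\,d\chi .
\]
The sequence $\omega_j$ is non-increasing. Flatness and the assumption on $D$ give
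\begin{equation}\label{Eq_omega}
\omega_{m_0}\le e^{Mk}\rho,\qquad \omega_{m_2}\ge D\rho^2/16\ge e^{-Lk}\rho/16 .
\end{equation}
Hence $\log(\omega_{m_0}/\omega_{m_2})\le\tau:=(M+L+3)k$. We choose $\kappa$ so that
\begin{equation}\label{Eq_kappa}
\frac{\tau}{(1-\beta)\eta}\le\frac{\delta n}4 .
\end{equation}

\emph{Step 1: most coordinates give almost periods.} Put
\[
\theta_j(i)=\int(1-\phi_i)\,d\sigma_j=1-\EE\,\psi_j\big((X_i-X_i')e_i+V\big).
\]
Since $\psi_j\le1$ and $\PP(X_i\ne X_i')\ge1-\beta$, for every $\eta'\in(0,1)$ we have
\begin{equation}\label{Eq_period}
\theta_j(i)\le(1-\beta)\eta'\ \Longrightarrow\ te_i+V\in\Per_j(\eta')\text{ for some value }t\ne0\text{ of }X_i-X_i'.
\end{equation}
The identity $\omega_j/\omega_{j-1}=1-\theta_{j-1}(j)$ yields
\begin{equation}\label{Eq_forward}
\sum_{m_0<j\le m_2}\theta_{j-1}(j)\le\tau .
\end{equation}
Moreover, for $m_0\le j\le m_2$, Jensen's inequality and the bound $xe^{1-x}\le1$ give
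\begin{equation}\label{Eq_backward}
\exp\Big(\sum_{m_0<i\le j}\theta_j(i)\Big)\le\frac1{\omega_j}\int\prod_{i\le m_0}\phi_i\prod_{m_0<i\le j}\big(\phi_ie^{1-\phi_i}\big)\,d\chi\le\frac{\omega_{m_0}}{\omega_j}\le e^\tau .
\end{equation}

\emph{Step 2: there are few almost periods.} Let $m_1\le j\le m_2$. By \eqref{Eq_kappa} and \eqref{Eq_backward}, at most $\delta n/4\le|J|/2$ indices $i\in J$ have $\theta_j(i)>(1-\beta)\eta$. So one of the sets $B_t$ contains at least $r/2$ indices with $\theta_j(i)\le(1-\beta)\eta$. By \eqref{Eq_period} and \eqref{Eq_blocks}, the span of $\Per_j(\eta)$ has dimension at least $r/2\ge\delta k/2$. Lemma \ref{Lem_per} and \eqref{Eq_omega} now give
\begin{equation}\label{Eq_lists}
\begin{aligned}
|\Per_j(\eta)|&\le256\,e^{Lk}\rho^{-1}(C_{\ref{Lem_per}}\sqrt\eta)^{\delta k/2}&&(m_1\le j\le m_2),\\
|\Per_j(1/4)|&\le256\,e^{Lk}\rho^{-1}&&(m_0\le j\le m_2).
\end{aligned}
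\end{equation}

\emph{Step 3: passing from $V_{j-1}$ to $V_j$.} Call an index $j\in(m_0,m_2]$
\begin{itemize}
\item \emph{good} if $j>m_1$ and $\theta_{j-1}(j)\le(1-\beta)\eta$;
\item \emph{bad} if $\theta_{j-1}(j)>(1-\beta)/4$;
\item \emph{ordinary} otherwise.
\end{itemize}
By \eqref{Eq_forward} and \eqref{Eq_kappa}, there are at most $4\tau/(1-\beta)$ bad indices and at least $\lfloor\delta n\rfloor-\delta n/4\ge\delta n/2$ good ones. Put $\eta_j=\eta$ for good $j$ and $\eta_j=1/4$ for ordinary $j$.

Suppose that $j$ is not bad. Every coset in $\Per_{j-1}(\eta_j)$ meets $\Delta_{j-1}$. By \eqref{Eq_cong}, the space $V_{j-1}$ determines how the cosets of $V$ partition $\Delta_{j-1}$, and hence the value of $\psi_{j-1}$ on each part. So from $V_{j-1}$ and $\eta_j$ alone we can form a list $\mathcal L_j\subset\Delta_{j-1}$ with exactly one representative of each element of $\Per_{j-1}(\eta_j)$. By \eqref{Eq_period}, there are $u\in\mathcal L_j$ and a nonzero value $t$ of $X_j-X_j'$ such that
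\[
v_j:=te_j-u\in V .
\]
This vector lies in $\Delta_j-\Delta_j$ and its $j$-th coordinate is nonzero. Thus $v_j\in V_j\setminus V_{j-1}$. Given $V_{j-1}$ and $\eta_j$, there are at most $q^2|\mathcal L_j|$ choices for $v_j$.

For each $j\in(m_0,m_2]$, the space $V_j$ is spanned by $V_{j-1}$, by $v_j$ if $j$ is not bad, and by $s_j$ further vectors of $\Sigma$, where
\[
s_j=\dim V_j-\dim V_{j-1}-\mathbf 1_{\{j\text{ is not bad}\}}\ge0 .
\]
Since $\dim V_{m_2}\le m_2$ and $\dim V_{m_0}>m_0-s$, we have
\[
\sum_js_j\le s':=s+\lfloor4\tau/(1-\beta)\rfloor .
\]
Note that $s'\le Ck$ with $C$ independent of $\eta$.

\emph{Step 4: counting.} There are at most $e^{C_{\ref{Lem_first}}kn}\rho^{-m_0}$ choices for $V_{m_0}$. There are at most $3^n$ choices for the types of the indices, $2^{n+s'}$ for the sequence $(s_j)$, and $q^{5ns'}$ for all the further vectors. Given these data, choose the $v_j$ in increasing order of $j$. At each step $V_{j-1}$ is known, so by \eqref{Eq_lists} the total number of choices is at most
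\[
\big(256\,q^2e^{Lk}/\rho\big)^{m_2-m_0}\,(C_{\ref{Lem_per}}\sqrt\eta)^{(\delta k/2)(\delta n/2)}.
\]
All these choices together determine $V_{m_2}$, and their product has the required form.
\end{proof}

\subsection{The proof of Proposition \ref{Pro_small}}

\begin{proof}[\textsf{Proof of Proposition \ref{Pro_small}}]
By Lemmas \ref{Lem_first} and \ref{Lem_last}, the number of $V\in\mathcal V$ with $D(V)\le e^{-Lk}/\rho$ is at most
\[
\exp\big((C_{\ref{Lem_first}}+C_{\ref{Lem_last}}-L\delta/2)kn\big)\rho^{-n}.
\]
Choose $L$ so that this is at most $(\beta/(16q))^{kn}\rho^{-n}$. By Lemmas \ref{Lem_last} and \ref{Lem_expose} and the bound $D\le4/\rho$, the number of the remaining $V\in\mathcal V$ is at most
\[
4^ne^{(C_{\ref{Lem_last}}+C_{\ref{Lem_expose}})kn}(C_{\ref{Lem_per}}\sqrt\eta)^{\delta^2kn/4}\rho^{-n}.
\]
Choose $\eta$ so that this is also at most $(\beta/(16q))^{kn}\rho^{-n}$, and then choose $\kappa$.

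For $V\in\mathcal V$ we have $\PP(\mathcal R(A)=V)\le\rho^n$, because all the rows must lie in $V$. Summing over the classes, the probability that $\mathcal R(A)$ has codimension $k$ and is flat and incompressible is at most
\[
2n(2q)^n(\beta/(16q))^{kn}\le\tfrac12\beta^{kn}.
\]
Adding the bound of Lemma \ref{Lem_swap} completes the proof.
\end{proof}

\section{Subspaces of large codimension}

The main result of this section is valid for all $k$, and is useful when $k$ is proportional to $n$.

\begin{mypropo}\label{Pro_large}
For every $\gamma\in(0,1)$ there is $n_{\ref{Pro_large}}$, depending only on $q,\beta,\gamma$, such that for $n\ge n_{\ref{Pro_large}}$ and $1\le k\le n$,
\[
\PP(\rank A=n-k)\le\beta^{kn-5\gamma n^2}.
\]
\end{mypropo}

In this section $n$ is large, and the $o(\cdot)$ terms depend only on $q,\beta,\gamma$. We set
\[
N=qn,\qquad T=\log^2N,\qquad R=\lceil T^{4q/\gamma}\rceil,\qquad Q=2R+1,\qquad \mathcal X=\{-R,\dots,R\}^N,
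\]
and we fix a prime $p$ with $N^{1/8}\le p\le2N^{1/8}$. Then $Q\le p$ and $R^{\gamma n}\ge T^{4N}$.

\subsection{Size of the net}
We start with a variant of Lindsey's lemma. The usual $\ell^2$ argument modulo $p$ would give a bound of order $p^N$, which is too weak for us.

\begin{mylem}\label{Lem_orth}
Let $\mathcal A,\mathcal B\subset\mathcal X$, and suppose that at least $2|\mathcal A||\mathcal B|/p$ of the pairs $(x,y)\in\mathcal A\times\mathcal B$ satisfy $\langle x,y\rangle=0$. Then $|\mathcal A||\mathcal B|\le(9Q)^N$.
\end{mylem}

\begin{proof}
Assume that both sets are nonempty. Expanding the indicator of $p\mid\langle x,y\rangle$ in characters, we find a $p$-th root of unity $z\ne1$ with
\begin{equation}\label{Eq_bias}
\Big|\sum_{x\in\mathcal A}\sum_{y\in\mathcal B}z^{\langle x,y\rangle}\Big|\ge\frac{|\mathcal A||\mathcal B|}p .
\end{equation}
Let $v=p^7$ and $1/u+1/v=1$. We claim that for all complex functions $f,g$ on $\{-R,\dots,R\}$,
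\begin{equation}\label{Eq_onedim}
\Big|\sum_{x,y}f(x)g(y)z^{xy}\Big|\le(8Q)^{1/v}\Vert f\Vert_u\Vert g\Vert_u .
\end{equation}
Normalize so that $\Vert f\Vert_1=\Vert g\Vert_1=1$; the left side is then at most $1$. Let $h(f)=\sum_x|f(x)|\log(1/|f(x)|)\le\log Q$. Jensen's inequality gives $\Vert f\Vert_u\ge e^{-h(f)/v}$.

Suppose first that $|f|\ge Q^{-2}$ at no more than one point. Since $t\log(1/t)\le\sqrt t$ on $(0,1]$, we get $h(f)\le2$. So $\Vert f\Vert_u\Vert g\Vert_u\ge(e^2Q)^{-1/v}$, and \eqref{Eq_onedim} holds. The same applies with $f$ and $g$ exchanged.

Otherwise there are $x_1\ne x_2$ and $y_1\ne y_2$ with $|f(x_i)|,|g(y_j)|\ge Q^{-2}$. Multiply $f$ by a unimodular constant so that the sum in \eqref{Eq_onedim} is nonnegative, and let $\vartheta_{ij}$ be the argument of $f(x_i)g(y_j)z^{x_iy_j}$. Then $\vartheta_{11}-\vartheta_{12}-\vartheta_{21}+\vartheta_{22}$ is an argument of $z^{(x_1-x_2)(y_1-y_2)}$. This is a $p$-th root of unity different from $1$, because $p$ is a prime larger than $2R$. Hence some $\vartheta_{ij}$ is at distance at least $\pi/(2p)$ from $2\pi\Z$, and so $1-\cos\vartheta_{ij}\ge1/(2p^2)$. Taking real parts, we see that the sum is at most
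\[
1-\frac1{2p^2Q^4}\le e^{-1/(2p^6)}\le Q^{-1/v}\le Q^{1/v}\Vert f\Vert_u\Vert g\Vert_u .
\]
This proves \eqref{Eq_onedim}.

Thus the matrix $F=(z^{xy})$ has $\ell^u\to\ell^v$ norm at most $(8Q)^{1/v}$. Since $u\le v$, these norms are submultiplicative under tensor products, as in \cite[Lemma 2]{Bec}. Indeed, by Minkowski's inequality, for any matrix $G$,
\begin{align*}
\Vert(F\otimes G)f\Vert_v&\le\Vert G\Vert_{u\to v}\Vert(F\otimes\mathrm{Id})f\Vert_{\ell^v_{y_1}(\ell^u_{x_2})}\\
&\le\Vert G\Vert_{u\to v}\Vert(F\otimes\mathrm{Id})f\Vert_{\ell^u_{x_2}(\ell^v_{y_1})}\le\Vert G\Vert_{u\to v}\Vert F\Vert_{u\to v}\Vert f\Vert_u .
\end{align*}
Applying the resulting bound for $F^{\otimes N}$ to the indicators of $\mathcal A$ and $\mathcal B$, we obtain from \eqref{Eq_bias} that
\[
|\mathcal A||\mathcal B|/p\le(8Q)^{N/v}(|\mathcal A||\mathcal B|)^{1-1/v}.
\]
So $|\mathcal A||\mathcal B|\le(8Q)^Np^v$. Finally, $p^v=e^{o(N)}$.
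\end{proof}

The construction of the net follows the container method of Kleitman and Winston \cite{KW}.

\begin{mylem}\label{Lem_net}
There is a family $\mathcal N$ of $e^{o(n^2)}$ subspaces of $\R^N$ with the following property. For every rational $E\subset\R^N$ with $H(E)\le T^N$, some $E'\in\mathcal N$ satisfies
\[
\dim E'=\dim E\le\dim(E\cap E')+\gamma n .
\]
\end{mylem}

\begin{proof}
It is enough to treat the subspaces $E$ of one dimension $r$. Put $\alpha=R^rT^{-N}$. By Lemma \ref{Lem_box},
\[
|E\cap\mathcal X|\ge\alpha,\qquad|E^\perp\cap\mathcal X|\ge R^{N-r}T^{-N}.
\]
Start with $\mathcal B=\mathcal X$. As long as some $x\in E\cap\mathcal X$ satisfies $|\mathcal B\cap x^\perp|<2|\mathcal B|/p$, replace $\mathcal B$ by $\mathcal B\cap x^\perp$. The set $\mathcal B$ always contains $E^\perp\cap\mathcal X$, so the process stops after at most $m=\lfloor N\log Q/\log(p/2)\rfloor$ steps. For the final $\mathcal B$, define the container of $E$ by
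\[
\mathcal C=\{x\in\mathcal X:|\mathcal B\cap x^\perp|\ge2|\mathcal B|/p\}.
\]
Then $E\cap\mathcal X\subset\mathcal C$. Lemma \ref{Lem_orth} and $Q\le3R$ give
\begin{equation}\label{Eq_container}
|\mathcal C|\le(27R)^N/|\mathcal B|\le(27T^2)^N\alpha .
\end{equation}
The container is determined by the chosen vectors, which we pad with zeros to a list of length $m$. So the number of containers is at most
\[
Q^{Nm}=\exp\Big(O\Big(\frac{n^2(\log\log n)^2}{\log n}\Big)\Big).
\]

Among the subspaces with a given container, choose a maximal family whose pairwise intersections have dimension less than $r-\gamma n$. We claim that it has fewer than $\ell=\lceil3(27T^2)^N\rceil$ members. A subspace of dimension $d$ has an injective projection to $d$ coordinates, so it contains at most $Q^d$ points of $\mathcal X$. Two members of the family therefore share at most
\[
Q^{r-\gamma n}\le3^NR^rT^{-4N}=(3/T^3)^N\alpha\le\alpha/\ell
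\]
points of $\mathcal X$. If there were $\ell$ members, we would get
\[
|\mathcal C|\ge\ell\alpha-\binom\ell2\frac\alpha\ell\ge\frac{\ell\alpha}2,
\]
which contradicts \eqref{Eq_container}. Since $\ell=e^{o(n^2)}$, the union of these maximal families is the required net.
\end{proof}

\subsection{Approximating}

\begin{mylem}\label{Lem_approx}
Let $X$ be an admissible vector in $\R^n$. There is a family $\mathcal F_X$ of $e^{o(n^2)}$ subspaces of $\R^n$ such that for every subspace $V\subset\R^n$, some $W\in\mathcal F_X$ satisfies
\[
\dim(V+W)\le\dim V+\gamma n\qquad\text{and}\qquad\rho^X(V)\le\beta^{\,n-\dim W-2\gamma n}.
\]
\end{mylem}

\begin{proof}
Write $X_j=x_{j,\iota_j}$ with $\iota_j$ uniform on $[q]$. Index the coordinates of $\R^N$ by $[n]\times[q]$, and define a linear map $\Phi:\R^N\to\R^n$ by $\Phi e_{(j,l)}=x_{j,l}e_j$. Then $X=\Phi\zeta$, where $\zeta=\sum_je_{(j,\iota_j)}\in\{0,1\}^N$. We take $\mathcal F_X=\{\Phi E':E'\in\mathcal N\}$.

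Given $V$, choose a rational subspace $E\subset\Phi^{-1}(V)$ that minimizes $H(E)T^{-\dim E}$. This is the usual choice of a term in the canonical filtration of a lattice; compare \cite{RS}. The minimum exists because squared heights are positive integers. Comparison with $\{0\}$ shows that $H(E)\le T^N$.

Let $\Lambda=\Z^N\cap\Phi^{-1}(V)$, and let $\Gamma$ be the orthogonal projection of $\Lambda$ onto $E^\perp$. It is a lattice, since $E$ is rational. Let $\Gamma_1$ be a sublattice of $\Gamma$, and let $\Lambda_1$ be its preimage in $\Lambda$. The span $E_1$ of $\Lambda_1$ is a rational subspace of $\Phi^{-1}(V)$ of dimension $\dim E+\rank\Gamma_1$. By the choice of $E$,
\[
H(E)\det\Gamma_1=\det\Lambda_1\ge H(E_1)\ge H(E)\,T^{\rank\Gamma_1}.
\]
Thus Lemma \ref{Lem_RM} applies to $T^{-1}\Gamma$. It shows that the number of points of $\Gamma$ of norm at most $\sqrt N$ is at most
\[
\tfrac32\exp\big(100\pi(\log N+2)^2N/T^2\big)=e^{o(n)}.
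\]

If two values of $\zeta$ are mapped by $\Phi$ into the same coset of $V$, their difference lies in $\Lambda$ and has norm at most $\sqrt N$. So the values of $X$ in any one coset of $V$ are covered by $e^{o(n)}$ cosets of $\Phi E$. By Lemma \ref{Lem_odl},
\[
\rho^X(V)\le e^{o(n)}\beta^{\,n-\dim\Phi E}\le\beta^{\,n-\dim\Phi E-\gamma n}.
\]
Let $E'\in\mathcal N$ be given by Lemma \ref{Lem_net}, and put $W=\Phi E'$. The space $\Phi(E\cap E')$ is contained in $V$, and has codimension at most $\gamma n$ in both $W$ and $\Phi E$. Hence $\dim(V+W)\le\dim V+\gamma n$ and $\dim\Phi E\le\dim W+\gamma n$, as required.
\end{proof}

\subsection{The proof of Proposition \ref{Pro_large}}

\begin{proof}[\textsf{Proof of Proposition \ref{Pro_large}}]
We may assume that $k\ge\gamma n$, since otherwise the bound exceeds $1$. Let $g=\lfloor\gamma n\rfloor$, and let $\mathcal F$ be the union of the families $\mathcal F_X$ over the $n$ rows $X$ of $A$. This is a deterministic family of $e^{o(n^2)}$ subspaces. For $S\subset[n]$ put $U_S=\spn(\Row_i(A):i\in S)$.

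Suppose that $\rank A=n-k$. Choose $S$ of size $n-k$ with $U_S=\mathcal R(A)$, and apply Lemma \ref{Lem_approx} to $U_S$ and to a row that attains the maximum in $\rho(U_S)$. We obtain $W\in\mathcal F$, of dimension $w$ say, such that
\begin{enumerate}
\item $\dim(U_S+W)\le n-k+g$;
\item $\rho(U_S)\le\beta^{\,n-w-2\gamma n}$;
\item $\Row_i(A)\in U_S$ for all $i\notin S$.
\end{enumerate}

Now fix $S$ and $W$. By Lemma \ref{Lem_odl}(2) with $m=n-k$, $s=k-g$ and $u=\max(w-g,0)$, the probability of (1) is at most
\[
2^n\beta^{(k-g)(w-g)}\le2^n\beta^{\,kw-2\gamma n^2}.
\]
Conditions (1) and (2) involve only the rows in $S$. Given these rows, if (2) holds then (3) has probability at most
\[
\rho(U_S)^k\le\beta^{\,k(n-w)-2\gamma n^2}.
\]
The dimension $w$ cancels in the product of the two bounds. Summing over $S$ and $W$, we conclude that
\[
\PP(\rank A=n-k)\le4^n|\mathcal F|\,\beta^{\,kn-4\gamma n^2}\le\beta^{\,kn-5\gamma n^2}.\qedhere
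\]
\end{proof}

\section{The proof of Theorem \ref{Theo_main}}

\begin{proof}[\textsf{Proof of Theorem \ref{Theo_main}}]
We may assume that $b+\varepsilon<1$. Let $q=\lceil2/\varepsilon\rceil$ and $\beta=(\lfloor bq\rfloor+1)/q\le b+\varepsilon/2$. For a given $\varepsilon$ there are only finitely many possible values of $\beta$. By Lemma \ref{Lem_mix}, it is therefore enough to prove that
\[
\PP(\rank A\le n-k)\le(\beta+\varepsilon/2)^{kn}
\]
for $(q,\beta)$-admissible $A$, when $n$ is large in terms of $q,\beta,\varepsilon$.

Choose $\delta\in(0,1/10)$ so small that
\[
\lambda:=(2e/\delta)^\delta\beta^{1-5\delta}\le\beta+\varepsilon/4<1,
\]
and let $\kappa$ be given by Proposition \ref{Pro_small}. If $1\le j\le\kappa n$, then Lemma \ref{Lem_comp} and Proposition \ref{Pro_small} give
\[
\PP(\rank A=n-j)\le(2+n^j)\lambda^{jn}.
\]
If $\kappa n<j\le n$, then Proposition \ref{Pro_large} with $\gamma=\delta\kappa$ gives
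\[
\PP(\rank A=n-j)\le\beta^{(1-5\delta)jn}\le\lambda^{jn}.
\]
Consequently, for large $n$ and all $1\le k\le n$,
\[
\PP(\rank A\le n-k)\le3\sum_{j\ge k}(n\lambda^n)^j\le6(n\lambda^n)^k\le(\beta+\varepsilon/2)^{kn}.\qedhere
\]
\end{proof}

\begin{proof}[\textsf{Proof of Corollary \ref{Coro_iid}}]
The upper bound is Theorem \ref{Theo_main}. In case (1), the first $k$ rows vanish with probability $b^{kn}$. In case (2), the first $k+1$ rows coincide with probability $b^{kn}$. In case (3), all entries of the first $k+1$ rows equal a given most likely value of $\xi$ with probability $(b^{1+1/k})^{kn}$. Each of these events forces $\rank A\le n-k$.
\end{proof}

\end{document}
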